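\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\def\oM{\overline{M}}
\def\oQ{\overline{\mathbb Q}}
\def\bP{\mathbb P}
\def\bA{\mathbb A}
\def\bZ{\mathbb Z}
\def\bQ{\mathbb Q}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cQ{\mathcal Q}
\def\fa{\mathfrak a}
\def\eps{\varepsilon}
\def\dra{\dashrightarrow}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}

\newtheoremstyle{statement}{}{}{\itshape}{}{\scshape}{.}{ }{}
\newtheoremstyle{discussion}{}{}{}{}{\scshape}{.}{ }{}
\swapnumbers
\theoremstyle{statement}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{discussion}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Construction}[Theorem]{Construction}
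\newtheorem{Setup}[Theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title[Exceptional Curves on $\oM_{0,n}$]{Exceptional Curves on $\oM_{0,n}$\\ and Curves over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every curve defined over a number field is birational to an exceptional, and hence rigid,
curve on $\oM_{0,8}$ that meets the interior. The same holds on $\oM_{0,n}$ for all $n\ge8$,
whereas for $n\le7$ no exceptional curve meets the interior.
The proof uses automorphisms of a family of Coble surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A curve on a projective variety is rigid if no multiple of it moves. The simplest reason
for rigidity is that the curve is a component of the exceptional locus of a birational morphism.
If the variety is defined over $\oQ$, then so is each of its rigid curves.
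We show that for the moduli space $\oM_{0,n}$ of stable rational curves with a fixed number $n\ge8$
of markings, this is the only restriction on the birational type of such a curve.

Castravet and Tevelev \cite{CT1} produced exceptional loci that meet the interior $M_{0,n}$
using hypergraph morphisms, i.e., products of forgetful maps. Their divisorial examples
give extremal rays of the effective cone, see also \cite{CT3}. This cone was later shown to be
non-polyhedral for $n\ge10$ \cite{CLTU}, for $n\ge8$ \cite{Mu}, and finally for $n=7$,
where Braun \cite{Br} found infinitely many extremal divisors.

Much less is known at the other end of the range of dimensions.
The smallest exceptional locus found in \cite[\S7]{CT1} is a rational curve on $\oM_{0,12}$,
which comes from the dual Hesse configuration. Its interest lies in a theorem of
Keel and McKernan \cite{KM}: a curve that meets the interior and spans an edge of the Mori cone is rigid.
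Further examples are discussed in \cite{CT2,MS}.
Chen \cite{Ch} constructed rigid \emph{maps} with dense union of images for every $n\ge8$.
This is a weaker notion, and it is left open in \cite{CT2} whether their images are rigid curves.

Our main result is Theorem~\ref{Main}. For every $n\ge8$, a smooth projective curve is defined over $\oQ$
if and only if it is the normalization of the exceptional locus of a birational morphism
$\oM_{0,n}\to Z$, where this locus meets $M_{0,n}$ and $Z$ is a proper algebraic space.
So the single fivefold $\oM_{0,8}$ recognizes curves over number fields,
much as $M_{0,4}$ does in Belyi's theorem. The bound $8$ is optimal (Theorem~\ref{Seven}).
If one insists on hypergraph morphisms, whose targets are projective, then we lower the number
of markings from $12$ to $10$ (Theorem~\ref{Ten}).

The arithmetic enters through a simple observation. If a group contains the transformations
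$x\mapsto x+1$ and $x\mapsto sx$ of a line, where $s$ is a parameter, then it contains
$x\mapsto x+P(s)$ for every $P\in\bZ[s]$. Given finitely many \emph{algebraic} values of~$s$,
one can make $P$ vanish at all of them, with general derivatives.
We show that an open subset of $\oM_{0,8}$ is a blow-up of a family of surfaces
whose automorphisms act in this way on certain invariant curves, and that four of the centers
lie on these curves. We first place the given curve in the boundary, where it meets the centers very often.
Then we move it by an automorphism that keeps these intersection points but changes the tangent spaces
of the centers relative to the curve. The normal bundle of the proper transform becomes negative.
The idea of blowing up a point of an invariant curve on which automorphisms act through such an affine group
is due to Lesieutre \cite{Le}, see also Dinh and Oguiso \cite{DO}.
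They used it to construct automorphism groups that are not finitely generated.

The results are stated in Section~\ref{Results}, where the two short proofs are also given.
We construct the family of surfaces in Section~\ref{Family} and its automorphisms in Section~\ref{Auts}.
Section~\ref{MainProof} contains the proof of the main theorem.

\section{Exceptional Curves on $\oM_{0,n}$}\label{Results}

In this section the ground field is $\mathbb C$. Curves are irreducible.

\begin{Definition}
A curve $E$ on a projective variety $X$ \emph{moves} if there are a proper family of curves $S$
over a smooth curve and a morphism $S\to X$ with two-dimensional image which maps some fiber onto $E$.
Otherwise $E$ is \emph{rigid}. We call $E$ \emph{exceptional} if it is an irreducible component
of the exceptional locus of a birational morphism from $X$ to a normal proper algebraic space.
\end{Definition}

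Exceptional curves are rigid by the rigidity lemma.

\begin{Theorem}\label{Main}
Fix $n\ge8$. The following conditions on a smooth projective curve $C$ are equivalent.
\begin{enumerate}
\item[(a)] $C$ can be defined over $\oQ$.
\item[(b)] There is a birational morphism $\oM_{0,n}\to Z$ to a normal proper algebraic space
whose exceptional locus is a curve that meets $M_{0,n}$ and has normalization~$C$.
\item[(c)] $C$ is the normalization of a rigid curve on $\oM_{0,n}$ that meets $M_{0,n}$.
\end{enumerate}
If $n=8$ then, for each such $C$, the union of the curves in {\rm(b)} is Zariski dense.
\end{Theorem}

We have just seen that (b) implies (c). A rigid curve is an isolated point of the Hilbert scheme,
which is defined over $\bQ$, so (c) implies (a). The rest is proved in Section~\ref{MainProof}.

\begin{Theorem}\label{Seven}
If $n\le7$ then no exceptional curve on $\oM_{0,n}$ meets $M_{0,n}$.
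\end{Theorem}

\begin{proof}
We may assume that $n\ge5$. Let $X=\oM_{0,n}$ and let $\delta_j$ be the sum of the boundary divisors of type $(j,n-j)$.
Then $K_X+\Delta\sim_\bQ0$, where $\Delta$ is $\frac12\delta_2$, $\frac25\delta_2+\frac15\delta_3$,
or $\frac13\delta_2$ for $n=5,6,7$ respectively \cite[Lem.~3.5]{KM}. The pair $(X,\Delta)$ is klt.

Let $E$ be an exceptional curve of $X\to Z$ that meets the interior.
Replace $Z$ by an affine \'etale neighborhood of the image of $E$. The morphism is projective and birational,
so we now have an effective divisor $D$ with $-D$ relatively ample.
For small $\eps>0$ the pair $(X,\Delta+\eps D)$ is klt and its log canonical divisor is relatively anti-ample.
In this situation every component of the exceptional locus is covered by rational curves \cite[Th.~1]{Ka}.
So $E$ is rational. As noted in \cite[\S2]{CT2}, such a curve moves.
Indeed, $E$ meets the boundary with total multiplicity at least $3$, because some cross-ratio is not constant on it.
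Hence the dimension of $\Hom(\bP^1,X)$ at the normalization map is at least $\Delta\cdot E+n-3>3$.
This is a contradiction.
\end{proof}

\begin{Theorem}\label{Ten}
Let $\pi_\Gamma:\oM_{0,10}\to\oM_{0,6}\times(\oM_{0,4})^6$ be the product of the forgetful maps
that retain the subsets
\begin{gather*}
\{1,\ldots,6\},\quad\{1,2,7,8\},\quad\{1,2,9,10\},\\
\{3,4,7,9\},\quad\{3,4,8,10\},\quad\{5,6,7,10\},\quad\{5,6,8,9\}.
\end{gather*}
The intersection of its exceptional locus with $M_{0,10}$ consists of the two curves
$$(0,\ \infty,\ 1,\ -1,\ \pm i,\ \mp i,\ x,\ -x,\ 1/x,\ -1/x).$$
In particular, their closures are components of the exceptional locus of a birational morphism
to a projective variety, the Stein factorization of $\pi_\Gamma$.
\end{Theorem}

These curves are fixed by a Klein four-group; curves of this kind were considered in \cite{MS}.

\begin{proof}
Normalize $x_1=0$, $x_2=\infty$, $x_3=1$. On a fiber, $x_1,\ldots,x_6$ are constant.
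Each quadruple says that its last point is the image of its third point under a constant M\"obius transformation,
whose fixed points are its first two points. Putting $x=x_7$, we get
$$x_8=\lambda x,\qquad x_9=h(x)=\frac{ax+b}{x+c},\qquad x_{10}=\mu h(x),$$
where $\lambda\ne1$ and $b\ne0$. If the fiber is infinite, the other three relations hold identically in~$x$.
So $\mu h(x/\lambda)$ has the same fixed points as $h(x)$, and $\mu h(x)$ has the same fixed points as $h(x/\lambda)$.
The fixed points of $\mu h(x/\lambda)$ are the roots of $x^2+(\lambda c-\mu a)x-\lambda\mu b$.
Comparing constant terms gives $\lambda\mu=1$ and $\lambda=\mu$, so $\lambda=\mu=-1$.
Comparing linear terms gives $a=c=0$. Finally, $b=1$ since $h(1)=1$.
Conversely, the two curves are visibly contracted.
\end{proof}

\begin{Remark}
Theorem~\ref{Main}(b) cannot hold with $Z$ projective when $n=8$: the contracted face of the Mori cone would contain
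a boundary curve, since the F-conjecture is true for $\oM_{0,8}$ \cite{FM}.
The curves that we construct may be singular.
We do not decide whether $10$ is optimal for projective targets,
or whether $M_{0,7}$ meets a rigid curve that is not exceptional.
\end{Remark}

\section{A Family of Surfaces in $\oM_{0,n}$}\label{Family}

From now on the ground field is $k=\oQ$, we fix $n\ge8$, and $X=\oM_{0,n}$.

\begin{Construction}
In $\bP^2$ with affine coordinates $(u,v)$, take the lines
$$L_1:u=1,\quad L_2:u=-1,\quad L_3:v=1,\quad L_4:v=-1,\quad L_5:u=v.$$
Let $\alpha=L_1\cap L_2$ and $\beta=L_3\cap L_4$.
If $n>8$, choose new lines $L_9,\ldots,L_n$ one after another, each through two intersection points of earlier lines.
This is possible for any $n$, because repeated joins and intersections produce all rational lines.
For a general point $p=(a,b)$, let $L_6$ be the conic
$$Q:=(a+b)(uv+1)-(ab+1)(u+v)=0.$$
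It is a general conic through $\alpha$, $\beta$, $(1,-1)$, $(-1,1)$, and $p$ is a general point on it.
Thus the curves $L_i$ are pairwise transversal, and no line through $p$ contains two of their intersection points.
Let $Y$ be the blow-up of $p$ and all these points. Projection from $p$ makes $Y\to\bP^1$
a family of stable curves, with $n-2$ sections given by the $L_i$.
So $Y$ maps to the universal curve $\oM_{0,n-1}$. We give its extra marking the label $7$.

The pencil of conics
$$G:\quad Q+\mu(u-v)=0$$
has four distinct base points, namely $\alpha$, $\beta$, and $L_5\cap L_6$. So it is base point free on $Y$.
Its general member is transversal to the marked sections and to the components of singular fibers,
and it avoids their intersection points. These members form a family $\cG\to B$ over an affine open subset
$B\subset\bA^3_{a,b,\mu}$, which we shrink freely until Setup~\ref{Curve}.
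Let $\cU\to\cG$ be the pull-back of the universal curve $X\to\oM_{0,n-1}$; the last marking has label $8$.

Let $\cV\to\cG$ be the stable family obtained from $\cU\to\cG$ by keeping only the markings $1,2,3,4$.
We denote its marked sections by $R_1,\ldots,R_4$. Let $\Sigma\subset\cV$ be the image of section $7$.
\end{Construction}

For $l=1,\ldots,4$, the conic $G$ meets $L_l$ in one point $q_l$ other than $\alpha,\beta$.

\begin{Proposition}\label{Surfaces}
The morphisms $\cU\to B$ and $\cV\to B$ are smooth and projective. Moreover:
\begin{enumerate}
\item The markings $1,\ldots,7$ give an open immersion $\cG\subset\oM_{0,7}$.
Hence its preimage $X^\circ\subset X$ is open and is proper over $B$.
\item $\cU$ is a closed subvariety of $X^\circ$. Its conormal bundle is an iterated extension of $n-8$ line bundles,
each pulled back from a line bundle on $\cG$ of positive degree on $G$.
\item $\Sigma$ meets $R_l$ transversally along a section $W_l$ of $\cV\to B$, which lies over $q_l$.
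Over a neighborhood of $W_l$, the morphism $\cU\to\cV$ is the blow-up of $W_l$.
\item Write $\cG=B\times\bP^1_z$, with $q_1,\ldots,q_4$ given by $z=0,1,\kappa,\infty$.
Then $(a,b,\kappa):B\to\bA^3$ is \'etale.
\end{enumerate}
\end{Proposition}

\begin{proof}
The double cover $G\to\bP^1$ is unramified over the singular fibers of $Y$, so $G\times_{\bP^1}Y$ is smooth.
The same applies to the fiber of $\cV$. The fiber of $\cU$ is the blow-up of $G\times_{\bP^1}Y$ at the transversal
intersections of the diagonal with the marked sections. This gives smoothness and (3).

For (1) we may take $n=8$. A general line $\ell$ is determined by the point of $M_{0,5}$ given by $x_i=\ell\cap L_i$, $i\le5$.
Indeed, its point at infinity is the second fixed point of the M\"obius transformation
$(x_1,x_2,x_5)\mapsto(x_3,x_4,x_5)$, and then $u|_\ell$ and $v|_\ell$ are known.
The sixth marking determines the conic $L_6$, and so determines $p$.
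Thus the morphism from the threefold of pairs $(p,\ell)$ to $\oM_{0,6}$ is birational.
The family $Y\to\bP^1$ has $8$ nodes, and its sections have self-intersections $-2,-2,-2,-2,-3,-3$.
So $K_{\oM_{0,6}}=\sum\psi_i-2\delta$ has degree $14-16=-2$ on the pencil of lines through $p$.
The ramification divisor therefore has degree $0$ on a general pencil and is disjoint from it.
By Zariski's Main Theorem, our morphism is an open immersion once $p$ is restricted to an open set.
Then the surfaces $Y$ fill out an open subset of $\oM_{0,7}$, and $\cG$ is open in this subset.

For (2), add the markings $j=9,\ldots,n$ one at a time. Each step lifts $\cG$ to a section of the previous
universal curve, and extends its normal bundle by the normal bundle of this section.
The section has negative self-intersection over $G$: the line $L_j$ passes through two points that have already
been blown up, and negativity survives base change and further blow-ups. Now pull back by the flat morphism $X\to\oM_{0,n-1}$.

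Finally, the points $q_l$ are distinct for general $\mu$, whereas for $\mu=0$ the conic is smooth and $q_1=q_4\ne q_2=q_3$.
So $\kappa$ depends on $\mu$, which gives (4).
\end{proof}

\section{Automorphisms of Coble Surfaces}\label{Auts}

\begin{Notation}
Let $s=\bigl(\frac{a+1}{a-1}\bigr)^2$ and $t=\bigl(\frac{b-1}{b+1}\bigr)^2$.
We assume that they are invertible on~$B$, and we define $\chi_l=(s_l,t_l):B\to\bA^2$ by
$$\chi_1=(s,t),\quad\chi_2=(s^{-1},t^{-1}),\quad\chi_3=(t,s),\quad\chi_4=(t^{-1},s^{-1}).$$
\end{Notation}

\begin{Proposition}\label{Affine}
There are a relative bicanonical form $\omega$ on $\cV\to B$ with divisor $-(R_1+\ldots+R_4)$,
trivializations $R_l\simeq B\times\bP^1_{x_l}$, and automorphisms $\sigma,\tau,\theta$ of $\cV$ over $B$
with the following properties. They preserve $\omega$ and each $R_l$.
On $R_l$, the automorphism $\theta$ is $x_l\mapsto x_l+1$, while $\sigma$ and $\tau$ are affine transformations
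with linear parts $s_l$ and $t_l$.
\end{Proposition}

\begin{proof}
It suffices to work with the generic fiber $V\to G$ over $k(B)$.
It is the pull-back of $\oM_{0,5}\to\oM_{0,4}$ under a map of degree $4$, so $R_l^2=-4$.
We identify each $R_l$ with $G$. There are twelve singular fibers. They lie over the points where $G$ meets
the six lines joining $p$ to the points $L_i\cap L_j$, $i,j\le4$.
The lines $p\alpha$ and $p\beta$ cut out $\alpha+\alpha'$ and $\beta+\beta'$, and give the four fibers of type $12|34$.
The lines through $\pm(1,1)$ give the fibers of type $13|24$, and those through $\pm(1,-1)$ give type $14|23$.

In the fibers over $\alpha,\beta$, contract the components that meet $R_1$ and $R_2$.
In the fibers over $\alpha',\beta'$, contract those that meet $R_3$ and $R_4$.
On the resulting surface $V'$ we have
$$R_1+R_2\sim R_3+R_4\sim-K_{V'},$$
as one sees by intersecting with $R_1$ and with all components of fibers.
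So $V'$ is a relatively minimal genus one fibration, in which $R_1+R_2$ and $R_3+R_4$ are fibers of type $I_2$.
The surface $V$ is the blow-up of their four nodes. Hence $-2K_V\sim\sum R_l$, which defines $\omega$ up to a scalar.
Translations of the fibration act regularly on $V'$ and permute the nodes, so they lift to $V$.
They preserve $\omega$, since its divisor is vertical and they preserve the invariant form on the generic fiber.

A divisor $D$ of degree $0$ on every $R_l$ defines a translation, which acts on each of the two $I_2$ fibers
through the class of $D$ in its $\Pic^0=\mathbb G_m$.
Explicitly, put the nodes at $0$ and $\infty$ on both components. Suppose that $D$ cuts out $\operatorname{div}h$
on one component and misses the other. Then the translation multiplies the coordinate by $h(0)/h(\infty)$
on the first component, and by the inverse on the second.
We take $\infty$ to be $\alpha$ on $R_1,R_2$ and $\alpha'$ on $R_3,R_4$.

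For a vertex $e=(\pm1,\pm1)$, let $E_e$ be the sum of the two fiber components over $G\cap pe$ that meet $R_1$.
Let $\tau_1$ and $\tau_2$ be the translations by $D=E_e-E_{-e}$ for $e=(1,1)$ and $e=(1,-1)$.
The first divisor meets only $R_1,R_3$ and the second only $R_1,R_4$. In both cases
$$h=\frac{\psi-\psi(e)}{\psi-\psi(-e)},\qquad\text{where}\quad\psi=\frac{v-b}{u-a}.$$
The slope $\psi$ has poles at $\alpha,\alpha'$ and zeros at $\beta,\beta'$.
So the linear parts of $\tau_1$ and $\tau_2$ on $R_1,\ldots,R_4$ are
$(m_1,m_1^{-1},m_1,m_1^{-1})$ and $(m_2,m_2^{-1},m_2^{-1},m_2)$, where
$$m_1=\frac{(b-1)(a+1)}{(a-1)(b+1)},\qquad m_2=\frac{(b+1)(a+1)}{(a-1)(b-1)}.$$
Since $m_1m_2=s$ and $m_1/m_2=t$, we can take $\sigma=\tau_1\tau_2$ and $\tau=\tau_1\tau_2^{-1}$.

Exchanging the roles of $\beta$ and $\beta'$ gives a second genus one fibration and a translation $\tau_1'$.
On each $R_l$ it fixes $\infty$ and has the same linear part as $\tau_1$, but its finite fixed point is different.
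So $\theta=\tau'_1\tau_1^{-1}$ acts on each $R_l$ by adding a non-zero constant. We scale $x_l$ so that this constant is $1$.
\end{proof}

We record two more properties of $\cV$, both valid after shrinking $B$.
First, on a fiber we have $K_V\cdot\Sigma=-2$, so $\Sigma^2=0$.
Hence the conormal bundle of $\Sigma\subset\cV$ has a nowhere vanishing section $\nu$.
Second, contracting the fiber components that miss $R_l$ gives a $\bP^1$-bundle, which is trivial where $x_l\ne\infty$.
So a neighborhood of $R_l\setminus\{x_l=\infty\}$ is identified with a neighborhood of $\{y=0\}$
in $B\times\bA^2_{x,y}$, where $x=x_l$.

\begin{Setup}\label{Curve}
We now fix $B\subset\bA^3\subset\bP^3$, and write $\partial$ for the surface $\bP^3\setminus B$.
Let $C$ be a smooth projective curve over $k$. Embed it in $\bP^3$ and apply a general projective transformation.
Then $C$ meets $\partial$ transversally at smooth points, and $s,t$ are not constant on $C$.
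Let $T=C\cap\partial$ and $C^\circ=C\setminus T$.

Let $\Phi\subset\bA^2$ be the union of all conjugates over $\bQ$ of the closures of the four curves $\chi_l(C^\circ)$.
Let $J=2\deg\Phi$. Let $H$ be the group generated by $\sigma$ and by $\theta_j=\tau^j\theta\tau^{-j}$ for $0\le j\le J$.
For a polynomial $P=\sum c_{ij}\lambda_1^i\lambda_2^j\in\bZ[\lambda_1,\lambda_2]$ of degree at most $J$ in $\lambda_2$, put
$$g_P=\prod(\sigma^i\theta_j\sigma^{-i})^{c_{ij}}\in H,$$
with the factors in any order. It acts on $R_l$ by
\begin{equation}\label{Translation}
x_l\mapsto x_l+P\circ\chi_l.
\end{equation}
\end{Setup}

The words $g_P$ will be very long, so we have to control them over $T$, where the family degenerates.
This is possible because $s$ and $t$ have no common zero or pole, and it is the reason for leaving $\tau$ out of $H$.

\begin{Lemma}\label{Extension}
There is a smooth morphism $\cV^+\to\bP^3$, equal to $\cV$ over $B$, such that $H$ acts regularly on $\cV^+$ and,
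for every $c\in T$, one of the sections $W_l$ extends to a section of $\cV^+$ near $c$.
\end{Lemma}

\begin{proof}
Let $D$ be a component of $\partial$. Take an affine neighborhood $\Spec A$ of $C\cap D$
which misses the other components and in which $D$ has an equation $\eps$.
One of $s,t$ has order $0$ along $D$, so we can choose $l$ with $s_l\in A^*$.
Use the coordinates $x,y$ near $R_l$. Each generator of $H$, and the inverse of each generator, has the form
$$(x,y)\mapsto(\lambda x+\lambda'+yF_1,\ \rho y+y^2F_2).$$
Here $\lambda\in A^*$ and $\lambda'\in A[\eps^{-1}]$, while $F_1,F_2$ are polynomials in $x,y$ over $A[\eps^{-1}]$
divided by powers of a polynomial $1+yF_0$. We may use the same $F_0$ throughout, and assume that the chart
contains $\{1+yF_0\ne0\}$. The function $\rho$ is invertible on $\{y=0\}$, so it does not depend on $x$.
The same is true of the leading coefficient of $\omega$ with respect to $(dx\wedge dy)^2/y$.
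Invariance of $\omega$ now gives $\rho=\lambda^{-2}\in A^*$.

Substitute $x=\eps^{-M}x'$ and $y=\eps^Ny'$, with $N\gg M\gg0$. The map becomes
$$(x',y')\mapsto(\lambda x'+\eps^M\lambda'+\eps^{M+N}y'F_1,\ \rho y'+\eps^Ny'^2F_2),$$
and $1+yF_0$ becomes an element of $1+\eps A[x',y']$.
So our finitely many maps are regular at every point of the divisor $\{\eps=0\}$ in $\Spec A[x',y']$.
For large $M$ the section $W_l$ is regular in these coordinates too.
Glue the open set $\{1+yF_0\ne0\}\subset\Spec A[x',y']$ to $\cV$ along its part over $B$, and do this for each $D$.
The result is separated, since the charts overlap only over~$B$.
\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{MainProof}

We keep Setup~\ref{Curve}. For a non-constant morphism $\gamma$ from $C$ to a smooth variety, let $N^*_\gamma$ be
the kernel of $\gamma^*\Omega\to\Omega_C$. By a \emph{section} $\gamma:C\to X$ we mean the extension of a section
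of $\cU\to B$ over $C^\circ$. It is birational onto its image. The main step is the following.

\begin{Proposition}\label{Positive}
For every $m$ there is a section $\gamma:C\to X$ such that $N^*_\gamma(-mT)$ is ample.
\end{Proposition}

We use three standard facts about vector bundles on a smooth projective curve \cite[Ch.~6]{La}.
Ampleness is open in families. An extension of ample bundles is ample.
A bundle that contains an ample subsheaf of the same rank is ample.

\begin{Construction}
We start with a curve in $\Sigma$. Over $C^\circ$, this divisor is $C^\circ\times\bP^1$.
For each $c\in T$, take $l$ as in Lemma~\ref{Extension} and apply to $C\times\bP^1$ a long sequence of
elementary transformations centered at the point of $q_l$ over $c$. This replaces a fiber coordinate $w$ vanishing
on $q_l$ by $w/\eps^N$. Since $W_l$ extends across $c$, we get a ruled surface $F\to C$ such that
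$F\dra\cV^+$ is defined outside a finite set.

Let $C_0\subset F$ be a general member of a very ample linear system of sections. It gives an embedding
$\gamma_0:C\to\cV^+$. Write $N^*=N^*_{\gamma_0}$; this bundle has rank $4$.
Let $S_l\subset C$ be the set of points where $C_0$ meets $q_l$, and let $S=\bigsqcup S_l$.
By Bertini's theorem these intersections are transversal, and $S$ avoids $T$ and the zeros of $ds|_C$.
In particular, $C_0$ is transversal to $R_l$ at the points of $S_l$.
The sets $S_l$ become arbitrarily large with the degree of the linear system.

The points $\chi_l(c)$, for $c\in S_l$ and $l=1,\ldots,4$, are pairwise distinct. Indeed, the pairs of distinct points
$q_l(c)$, $q_{l'}(c')$ with $\chi_l(c)=\chi_{l'}(c')$ form a family of dimension at most $1$,
and each pair imposes two conditions on $C_0$.
\end{Construction}

For $c\in S_l$, restriction identifies the fiber $N^*|_c$ with the cotangent space of $R_l$.
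Let $\Pi_c\subset N^*|_c$ be the $3$-dimensional subspace spanned by $ds$, $dt$, and the conormal line of $W_l\subset R_l$.
Given lines $\Lambda_c\subset\Pi_c$ for all $c\in S$, let $N^*(\Lambda)\supset N^*$ be the bundle of sections
which may have a simple pole at each $c\in S$, with leading coefficient in $\Lambda_c$.

\begin{Lemma}\label{Modification}
Fix $m$. If $|S_1|$ is large enough, then $N^*(\Lambda)(-mT)$ is ample for general $\Lambda$.
\end{Lemma}

\begin{proof}
It suffices to find one such $\Lambda$. For a rational function $f$ on $\cG$, pulled back to $\cV$, put
$$\nabla f=df-\frac{d(f\circ\gamma_0)}{d(s|_C)}\,ds.$$
This is a rational section of $N^*$, and $\nabla$ is a derivation. Consider the four sections
$$\nu,\qquad\nabla t,\qquad\eta_1=\frac{\nabla(1-z)}{1-z},\qquad\eta_2=\frac{\nabla(1-z/\kappa)}{1-z/\kappa}.$$
They are generically independent, because $s,t,\kappa,z$ are \'etale coordinates on $\Sigma$.

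Outside $S$, each of them has at most $e_0$ poles, counted with multiplicity, where $e_0$ does not depend on $C_0$
or its degree. Indeed, $\nu$, $ds$, $dt$, $d\log(1-z)$, and $d\log(1-z/\kappa)$ are fixed rational sections of the
pull-back of $\Omega_{\cV^+}$ to $F$. Their poles lie on the curves $q_l$ and on the fibers over $T$.
The form $ds|_C$ is fixed as well, and a logarithmic differential on $C$ has only simple poles.

For $c\in S_l$, let $z_l$ be a local equation of $q_l\subset\cG$ and let $\xi_c$ be the value of $\nabla z_l$ at $c$.
The vectors $\xi_c$, $\nu(c)$, and $\nabla t(c)$ are non-zero elements of $\Pi_c$.
At $c\in S\setminus S_1$, each $\eta_i$ has at most a simple pole, with leading coefficient proportional to $\xi_c$.
At $c\in S_1$ we have $z=0$, so $\eta_i$ is regular and its value is proportional to $\xi_c$.

Divide $S_1$ into three parts, each with more than $e_0+m|T|$ points. Let $\Lambda_c$ be spanned by $\nu(c)$
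on the first part, by $\nabla t(c)$ on the second part, and by $\xi_c$ at all other points of $S$.
As sections of $N^*(\Lambda)$, our four sections are then regular along $S$, and each vanishes on one of the three parts.
So they define a subsheaf of full rank which is a sum of line bundles of degree greater than $m|T|$.
\end{proof}

The next lemma is the only place where we use that $C$ is defined over $\oQ$.

\begin{Lemma}\label{Interpolation}
Let $P\in\bZ[\lambda_1,\lambda_2]$ run over the polynomials of degree at most $J$ in $\lambda_2$ that vanish at all the
points $\chi_l(c)$, $c\in S_l$. Their differentials at these points form a Zariski dense subset of $(k^2)^S$.
\end{Lemma}

\begin{proof}
Let $\Xi\subset\Phi$ be the finite set of all conjugates of these points.
The curve $\Phi$ contains no line $\lambda_1=\mathrm{const}$, so each such line contains at most $J/2$ points of $\Xi$.
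By Hermite interpolation in $\lambda_2$ and the Chinese remainder theorem in $\lambda_1$, polynomials over $k$
of degree at most $J$ in $\lambda_2$ have arbitrary $1$-jets along $\Xi$.
The subspace of those vanishing on $\Xi$ is defined over $\bQ$, so it is spanned by integer polynomials.
Thus the differentials in question form a subgroup that spans $(k^2)^S$. Such a subgroup is Zariski dense.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Positive}]
We first fix compactifications. Let $\overline\cV\to\bP^3$ be a smooth compactification of $\cV^+$.
Let $\overline\cU\to\bP^3$ be a compactification of $\cU$ that maps to $X$, to $\overline\cV$, and to $\bP^1_z$.
After blowing up over $\partial$, we may assume that the filtration of Proposition~\ref{Surfaces}(2) extends to a
filtration of the pull-back of $\Omega_X$ by subbundles. Its quotients are line bundles $\mathcal L_j$,
which agree with positive powers of $z^*\cO(1)$ over $B$, and a last quotient $\cQ$ that extends $\Omega_\cU$.
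A homomorphism of vector bundles on $\overline\cU$ that is regular over $B$ has poles bounded by a multiple of the
preimage of $\partial$. Choose one multiple $e_1$ that works for $\Omega_{\overline\cV}\dra\cQ$ and for the
isomorphisms from the powers of $z^*\cO(1)$ to the $\mathcal L_j$.

Now take $C_0$ with $|S_1|>(m+e_1)|T|$ so large that Lemma~\ref{Modification} applies with $m+e_1$ in place of $m$.
Let $g=g_P$, with $P$ as in Lemma~\ref{Interpolation}. By \eqref{Translation}, the divisor $g^{-1}(W_l)\subset R_l$ has equation
$$x_l-x_l(W_l)+P\circ\chi_l=0.$$
So it passes through $\gamma_0(c)$ for all $c\in S_l$. The differential of this equation spans a line $\Lambda_c\subset\Pi_c$.
By Lemma~\ref{Interpolation}, the resulting collections $\Lambda$ are Zariski dense among all collections.
Hence we can choose $P$ so that $N^*(\Lambda)(-(m+e_1)T)$ is ample.

Since $g$ is an automorphism of $\cV^+$, it identifies $N^*$ with $N^*_{g\gamma_0}$ on all of $C$.
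At $c\in S_l$, the curve $g\gamma_0$ meets $W_l$ and is transversal to $R_l$.
So near this point $W_l$ has equations $y=w=0$, where $y$ defines $R_l$ and $w$ vanishes on the curve.
The covector $dw$ spans $\Lambda_c$. By Proposition~\ref{Surfaces}(3), the curve has a proper transform in $\cU$;
let $\gamma$ be the resulting section. The function $w/y$ is regular at $\gamma(c)$ and vanishes on $\gamma$,
and its differential along $\gamma$ is $dw/y$. Therefore pull-back of forms gives an inclusion of bundles of rank $4$
$$N^*(\Lambda)(-e_1T)\subset\mathcal K:=\ker(\gamma^*\cQ\to\Omega_C).$$
So $\mathcal K(-mT)$ is ample.
The function $z\circ\gamma$ equals $0$ on $S_1$ and $1$ on $S_2$, so its degree is at least $|S_1|$.
Hence $\deg\gamma^*\mathcal L_j\ge|S_1|-e_1|T|>m|T|$.
Since $N^*_\gamma$ is an iterated extension of $\mathcal K$ and the $\gamma^*\mathcal L_j$, we are done.
\end{proof}

The image of a section may be singular over $T$. We check that this costs only a bounded amount of positivity.

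\begin{Lemma}\label{Singular}
There is a number $e_2$ with the following property. If $\gamma:C\to X$ is a section and $I$ is the ideal sheaf of $\gamma(C)$,
then the image of $d:\gamma^*I\to N_\gamma^*$ contains $N^*_\gamma(-e_2T)$.
\end{Lemma}

\begin{proof}
We have $\gamma^{-1}(X^\circ)=C^\circ$, and $C^\circ\to X^\circ$ is a closed embedding. So only the points of $T$ matter.
Let $\fa\subset\cO_X$ be an ideal with zero set $X\setminus X^\circ$ whose blow-up $X'$ resolves $X\dra\bP^3$.
As $X^\circ$ is proper over $B$, the exceptional divisor lies over $\partial$.
So there is an $r$, independent of $\gamma$, such that $\fa$ has order at most $r$ along $\gamma$ at every point of $T$.

Choose general local coordinates $w_1,\ldots,w_{n-3}$ on $X$ at a point of $\gamma(T)$.
On each branch of $\gamma(C)$, the order of $w_1$ is minimal among the coordinates and is at most $r$.
Expanding the branches in fractional powers of $w_1$, we get at most $r|T|$ distinct Puiseux arcs $\phi_i$ in $C$.
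We measure orders so that $w_1$ has order $1$.
Two of these arcs either have different centers in $C$, or their local parameters already differ in the leading term.
So they differ in order at most $1$ in $C\subset\bP^3$, and hence in $X'$.
Coordinates on $X'$ are given by coordinates on $X$ and by ratios of generators of $\fa$, with denominators of order at most $r$.
Thus the arcs differ in order at most $r+1$ in $X$. By generality, this is so for each coordinate $w_j$ with $j>1$.

The polynomial $f_j=\prod_i(w_j-w_j\circ\phi_i)\in k[[w_1]][w_j]$ lies in the completion of $I$. Along a branch,
$$df_j=\frac{\partial f_j}{\partial w_j}\Bigl(dw_j-\frac{d(w_j\circ\gamma)}{d(w_1\circ\gamma)}\,dw_1\Bigr).$$
The forms in parentheses are a local basis of $N^*_\gamma$, and $\partial f_j/\partial w_j$ has order at most $r(r+1)|T|$.
So we can take $e_2=r^2(r+1)|T|$.
\end{proof}

\begin{Lemma}\label{Escape}
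Let $D\subset X$ be a closed subset that contains no fiber of $\cU\to B$.
If $m$ is large and $\gamma$ is a section with $N^*_\gamma(-mT)$ ample, then $\gamma(C)\not\subset D$.
\end{Lemma}

\begin{proof}
The part of $D\cap\cU$ over $C^\circ$ has dimension at most $2$. Take smooth projective models of its two-dimensional
components, mapping to $C$ and to $X$. All but finitely many sections $\gamma$ contained in $D$ lift to sections $\gamma'$
of one of these surfaces, with $N^*_\gamma\to N^*_{\gamma'}$ non-zero. Ampleness then forces $\gamma'(C)^2<-m|T|$.
But the self-intersections of sections of a fibered surface are bounded below.
It suffices to see this on a relatively minimal model. It is standard for fibers of genus $0$ or $1$,
and in higher genus all but finitely many sections are constant, by the theorems of Manin--Grauert and de Franchis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
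Let $C$ be defined over $\oQ$. Take $m\ge e_2$ large, and let $E=\gamma(C)$ with $\gamma$ as in Proposition~\ref{Positive}.
Then $E$ has normalization $C$. It meets $M_{0,n}$ by Lemma~\ref{Escape}, applied to the boundary.
By Lemma~\ref{Singular}, the quotient of $\gamma^*I$ by its torsion is ample.
The irreducible components of $\bP(\gamma^*I)$ are the projectivization of this quotient and projective spaces in fibers,
so $\cO(1)$ is ample on $\bP(\gamma^*I)$. Since $\bP(\gamma^*I)\to\bP(I/I^2)$ is finite and surjective, $I/I^2$ is ample.

By Grauert's criterion \cite[\S3, Satz~8]{Gr}, a connected compact subspace with ample conormal sheaf can be contracted
to a normal point, leaving its complement unchanged. The resulting Moishezon space $Z$ is a proper algebraic space
and $X\to Z$ is algebraic, by \cite[Th.~7.3]{Ar}. This proves (b).

If $n=8$ then $\cU$ is open in $X$. Given any proper closed subset $D\subset X$, we may shrink $B$ at the outset
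so that $D$ contains no fiber of $\cU$. Lemma~\ref{Escape} then shows that $E\not\subset D$ for large $m$. This proves density.
\end{proof}

\end{document}
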